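\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SH}{\mathit{SH}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title[Coniveau one for Lagrangian fibrations]{The generalized Hodge conjecture in coniveau one for Lagrangian fibrations}
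\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective irreducible holomorphic symplectic manifold with a Lagrangian fibration, or more generally with an isotropic divisor class. We prove that every cohomology class orthogonal to the subalgebra generated by $H^2(X)$ is supported on a divisor. For the very general such manifold, this gives the generalized Hodge conjecture in coniveau one and the Hodge conjecture in codimension two. No assumption is made on the dimension, the deformation type, or the singular fibers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $2n$, with symplectic form $\sigma$ and Beauville--Bogomolov form $q$. Write $N^1H^k(X)$ for the space of classes in $H^k(X)=H^k(X,\Q)$ that vanish on some dense Zariski open set. In coniveau one, Grothendieck's generalized Hodge conjecture \cite{Gro} predicts that $N^1H^k(X)$ contains every Hodge substructure whose $(k,0)$-part is zero. All holomorphic forms on $X$ are polynomials in $\sigma$, so one expects the algebra $H^*(X)/N^1$ to be generated in degree two.

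Let $\SH\subseteq H^*(X)$ be the subalgebra generated by $H^2(X)$. The Poincar\'e pairing is nondegenerate on it \cite{Ver}, and so $H^*(X)=\SH\oplus\SH^\perp$. Our main result is the following.

\begin{thm}\label{main}
Suppose that $X$ has a nonzero divisor class $\ell$ with $q(\ell)=0$. Then
\[
\SH^\perp\subseteq N^1H^*(X).
\]
In particular, the algebra $H^*(X)/N^1$ is generated in degree two.
\end{thm}

The hypothesis holds if $X$ has a Lagrangian fibration. By Meyer's theorem, it also holds whenever $X$ has Picard number at least five. Let $T\subseteq H^2(X)$ be the transcendental part.

\begin{cor}\label{cor:main}
Let $X$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item The odd cohomology of $X$ is supported on a divisor. The Abel--Jacobi map from algebraically trivial cycles of codimension two to the intermediate Jacobian $J^3(X)$ is surjective.
\item The class $q^\vee\in H^4(X)$ dual to $q$ is algebraic. Every Hodge class in $H^4(X)$ is the sum of an algebraic class and a Hodge class in $\Sym^2T$.
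\item Suppose that the only Hodge endomorphisms of $T$ are scalars. Then $X$ satisfies the generalized Hodge conjecture in coniveau one in all degrees, and the Hodge conjecture in codimension two.
\end{enumerate}
\end{cor}

If $b_2(X)\geq5$, the condition in (3) holds for a very general deformation of $X$ that preserves $\ell$ and a polarization. If $b_2(X)=4$, the conclusion of (3) holds unconditionally; see Remark~\ref{rmk:ranktwo}.

The proof rests on the solution of the problem of the base. The following theorem is due to Hwang \cite{Hwang} when the base is smooth, a case for which Bakker and Schnell \cite{BS} gave a Hodge-theoretic proof. The general case was settled recently in \cite{OAIa}; see also \cite{Liu}.

\begin{thm}[Hwang, OpenAI]\label{thm:base}
The normal base of a Lagrangian fibration of $X$ is isomorphic to $\PP^n$.
\end{thm}

We use two further recent results. The first is the hyperk\"ahler SYZ conjecture \cite{OAIb,EM}, and the second excludes multiple fibers in codimension one \cite{Kim,KOS,KV}.

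\begin{thm}[OpenAI, Engel--Mauri]\label{thm:SYZ}
A nef isotropic line bundle on a compact irreducible holomorphic symplectic K\"ahler manifold is semiample.
\end{thm}

\begin{thm}[Kim, Kim--Oguiso--Shinder, Kamenova--Verbitsky]\label{thm:multiple}
Let $f\colon X\to\PP^n$ be a Lagrangian fibration and $E\subseteq\PP^n$ a prime divisor. Then the multiplicities of the components of $f^*E$ have no common factor.
\end{thm}

As in \cite{BS}, we study the fibration along rational curves of minimal degree in the base, which are now known to be lines. By a theorem of Matsushita, the preimage of a general line carries only one holomorphic $2$-form. The part of its second cohomology that varies with the line is therefore algebraic, and it provides sections of the relative Picard scheme over the line. We show that these sections move as much as possible when $X$ has Picard number two. We can then slide zero-cycles along lines, from one linear subspace of the base to the next smaller one, with an error controlled by powers of the augmentation ideal in the Pontryagin ring of a fiber. This disposes of the classes whose degree along the base is larger than their degree along the fibers. The second isotropic direction in the Picard group disposes of those for which it is smaller. The remaining classes, for which the two degrees agree, include the powers of $\sigma$ and also the exceptional Hodge classes. We treat them by induction on the degree, using translations by $C^\infty$ sections.

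\begin{remark}
Much is known about algebraic cycles for the known deformation types. The motives of moduli spaces of sheaves are built from those of surfaces \cite{Bulles,FFZ}. For manifolds of generalized Kummer type, Markman \cite{MarKum} proved the surjectivity in Corollary~\ref{cor:main}(1), and the Hodge conjecture is treated in \cite{WW} and the references there. For an arbitrary deformation type, the closest results that we know concern the Lefschetz standard conjecture for Lagrangian fibrations. They are due to Voisin \cite{VoiLef}, in degree two, and to Ancona, Cavicchi, Laterveer and Sacc\`a \cite{ACLS}, under hypotheses on the fibers. The idea of combining the Pontryagin product on the fibers with rational curves in the base occurs in the work of Lin \cite{Lin} on constant cycle subvarieties. Restriction to lines also plays a role in the recent work of Fu, Wang and Zheng \cite{FWZ}. Our argument does not reach higher coniveau, nor manifolds without an isotropic divisor class.
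\end{remark}

\subsection*{Outline}
In Section~\ref{sect:lines} we construct the sections over lines and prove that they move. In Section~\ref{sect:cycles} we use them to move zero-cycles. Section~\ref{sect:bigrading} recalls the bigrading on cohomology and treats the classes of large degree along the base. The inductive step is in Section~\ref{sect:translations}. Theorem~\ref{main} and its corollary are proved in Section~\ref{sect:proof}.

\subsection*{Notation and terminology}
Cohomology and Chow groups have rational coefficients, and Tate twists are omitted. Everything is clear for $n=1$, so we assume $n\geq2$.

In Sections \ref{sect:lines} to \ref{sect:translations}, we fix a Lagrangian fibration $f\colon X\to B=\PP^n$ and assume that \emph{$X$ has Picard number two}. There $\ell$ is the pullback of the hyperplane class, $D\subseteq B$ is the discriminant, and $B^\circ=B\setminus D$. A superscript $\circ$ indicates restriction to $B^\circ$, and $V$ is the variation of Hodge structure $R^1f^\circ_*\Q$.

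\section{Sections over lines}\label{sect:lines}

The aim of this section is Proposition~\ref{prop:moving}. We use the following known facts.

\begin{enumerate}
\item[(F1)] The morphism $f$ is flat, and all components of its fibers are Lagrangian \cite{Mat00}. The form $\sigma$ and an ample class induce isomorphisms $R^if_*\shO_X\cong\Omega^i_B$ \cite{Mat05}.
\item[(F2)] The real variation of Hodge structure $V_\R$ is irreducible \cite{VoiTor}.
\item[(F3)] The monodromy invariants in the cohomology of a smooth fiber are spanned by the powers of the polarization \cite{SY}. In particular, $V$ has no invariants.
\end{enumerate}

The assumption on the Picard number enters through the next lemma.

\begin{lem}\label{lem:monodromy}
The fiber over a general point of any component of $D$ is reduced, and the local monodromy of $V$ at such a point does not have the eigenvalue $-1$.
\end{lem}

\begin{proof}
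Let $E$ be a component of the preimage of a prime divisor in $B$. It misses the general fiber, so $q(E,\ell)=0$. As the Picard number is two, $[E]$ is proportional to $\ell$. A multiple of $E$ is then pulled back from $B$, so $E$ is the whole preimage. By Theorem~\ref{thm:multiple} it has multiplicity one.

By Hwang and Oguiso \cite[Thms.~1.3 and 1.4]{HO}, a general singular fiber is locally the product of a smooth germ with a germ of its characteristic cycle. A reduced characteristic cycle has type $\mathrm I_m$ (with $m=\infty$ allowed), $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$. The transversal singularities are thus plane curve singularities of type $A_1$, $A_2$, $A_3$ or $D_4$. The eigenvalues of their Milnor monodromy have order $1$, $3$, $4$ or $6$. The same holds for $V$, by the exact sequence
\[
0\to H^1(X_0)\to H^1(X_t)\to H^0(X_0,R^1\psi\,\Q)
\]
for the nearby cycles over a disk transverse to $D$.
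\end{proof}

The symplectic form turns a cotangent vector at $b\in B$ into a vector field along $X_b$. These vector fields commute, and their flows define a holomorphic action of the vector bundle $T^*B$ on $X$ over $B$. Put $\Gamma=R^1f_*\Z$, and embed it into $R^1f_*\shO_X\cong\Omega^1_B$. Over $B^\circ$, its image is commensurable with the lattice of periods of the action. We multiply the isomorphism by a positive integer so that the image is contained in that lattice. The local sections of $\Gamma$ are then closed $1$-forms that act trivially on $X$. By continuity this is true on all of $B$. For this point of view, see \cite{AR}.

Choose a Zariski open set $B^\sharp\supseteq B^\circ$, with complement of codimension at least two, over which the following hold: the fibers are reduced, $D$ is smooth, $f$ is topologically locally trivial along $D$, and
\[
G=\Pic^0(X/B)|_{B^\sharp}
\]
is a smooth separated group scheme. Analytically $G=T^*B^\sharp/\Gamma$. Hence $G$ acts on $f^{-1}(B^\sharp)$ and inherits a symplectic form $\sigma_G$ from the cotangent bundle. The abelian scheme $G^\circ$ acts algebraically on $X^\circ$, transitively on the fibers and with finite stabilizers. A continuous section $a$ of $G$, over any base change, has a class $[a]\in H^1(\Gamma)$.

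Let $Z_0$ be a dense Zariski open subset of the Grassmannian of lines, consisting of lines $L\subseteq B^\sharp$ that are transverse to $D$ and for which $X_L=f^{-1}(L)$ is smooth. For such a line, $\pi_1(L^\circ)$ surjects onto $\pi_1(B^\circ)$. By the local invariant cycle theorem, $\Gamma_\Q|_L$ is the direct image of $V|_{L^\circ}$. So (F3) gives $H^0(L,\Gamma_\Q)=H^2(L,\Gamma_\Q)=0$, and the polarization $\langle\ ,\ \rangle$ of $V$ polarizes the weight two Hodge structure
\[
H_L=H^1(L,\Gamma_\Q);
\]
see \cite{Zucker}.

\begin{lem}\label{lem:line}
There is a natural map $T\to H^1(B,\Gamma_\Q)$. For $L\in Z_0$ it induces an orthogonal decomposition $H_L=T\oplus W_L$, with $W_L$ of type $(1,1)$. Every element of $W_L$ has a nonzero multiple that is the class of an algebraic section of $G$ over $L$.
\end{lem}

\begin{proof}
The Hodge structure $T$ is irreducible, and $\sigma$ vanishes on a resolution of any component of any fiber. For weight reasons, $T$ therefore restricts to zero on every fiber. The Leray spectral sequence now gives the map.

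In the same way, $H_L$ is the space of classes in $H^2(X_L)$ that vanish on all fibers, modulo $\Q\ell$. The map $T\to H_L$ is injective because $\sigma|_{X_L}\neq0$. Since $\Omega_B^1|_L\cong\shO(-2)\oplus\shO(-1)^{n-1}$, we get from (F1) that
\[
h^2(X_L,\shO)=h^1(L,\Omega^1_B|_L)+h^0(L,\Omega^2_B|_L)=1.
\]
So the complement $W_L$ of $T$ has type $(1,1)$. By the Lefschetz theorem on $(1,1)$-classes, a multiple of any element of $W_L$ comes from a line bundle on $X_L$ that lies in $\Pic^0$ of every fiber.
\end{proof}

The local system formed by the spaces $W_L$ has finite monodromy group, since it preserves a lattice and a definite form. After shrinking $Z_0$, we can thus choose a connected finite \'etale cover $Z\to Z_0$ with the following property. Let $p\colon\cL\to Z$ be the universal line. Then the local system of the $H_L$ is constant on $Z$, with fiber
\[
H=T\oplus W=H^1(\cL,\Gamma_\Q),
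\]
and $W$ is spanned by classes of algebraic sections $\cL\to G$ over $B$.

\begin{lem}\label{lem:plane}
Let $\Pi\subseteq B$ be any plane containing a line of $Z_0$. Then the local system of the $H_L$ is not constant on the set of lines of $Z_0$ contained in $\Pi$.
\end{lem}

\begin{proof}
We use the Radon transform for the incidence correspondence between $\Pi$ and the dual plane $\Pi^\vee$. It induces an equivalence between the categories of perverse sheaves modulo constant sheaves, and its inverse is the Radon transform in the opposite direction \cite{Bry}.

Let $U$ be an irreducible summand of the local system $V_\C|_{\Pi^\circ}$. It is not constant, by (F3). By the decomposition theorem, the Radon transform of its intersection complex is the sum of shifted constant sheaves and one nonconstant simple perverse sheaf $U'$. The stalk of $U'$ at a general line $L$ is a summand of $H_L\otimes\C$. Suppose that the lemma fails. Then $U'$ cannot have full support. It is not supported at a point either, because the transform of such a sheaf is supported on a line. So the support of $U'$ is an irreducible curve $C\subseteq\Pi^\vee$. By inversion, $U$ is generically, up to a constant summand, the local system
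\[
b\longmapsto\bigoplus_{L\in C,\ b\in L}U'_L .
\]

Suppose that $\deg C\geq2$. A small loop around the dual curve of $C$ exchanges two of these summands, and so acts on $U$ with an eigenvalue $-1$. The dual curve is then a component of $D\cap\Pi$. We can take the loop inside a line of $Z_0$, and this contradicts Lemma~\ref{lem:monodromy}.

So $C$ is a pencil, and $U$ is constant along a general line $L'$ of this pencil. The fixed parts of $V$ along these lines form a nonzero rational subvariation on a Zariski open subset of $\Pi^\circ$. As $\pi_1(\Pi^\circ)$ surjects onto $\pi_1(B^\circ)$, this subvariation extends to $B^\circ$. By (F2), the whole of $V$ is constant along $L'$.

Let $Y$ be a resolution of $f^{-1}(L')$. Since $H^1(\PP^1)=0$, the Leray spectral sequence shows that every class in $H^2(Y)$ vanishing on the general fiber is a combination of components of fibers. But $\sigma$ pulls back to a nonzero holomorphic $2$-form on $Y$ that vanishes on the fibers. This is a contradiction.
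\end{proof}

\begin{prop}\label{prop:moving}
There is an algebraic section $s\colon\cL\to G$ over $B$ whose differential is injective at a general point of $\cL$.
\end{prop}

\begin{proof}
Choose $s$ so that its class $[s]\in W$ has trivial stabilizer in the finite monodromy group. Suppose that $ds$ has a kernel of dimension $c\geq1$ at a general point. We first show that $s$ extends over a plane. The argument is modeled on the study of families of rational curves in \cite{AV}.

The holomorphic form $s^*\sigma_G$ on the $\PP^1$-bundle $\cL$ is the pullback of a closed $2$-form $\beta$ on $Z$. Take a general point of $Z$, with line $L$. The tangent space of $Z$ there is $H^0(L,N_L)$, where $N_L\cong\shO(1)^{n-1}$. For general $b\in L$, the kernel of $ds$ is tangent to the fiber of $\cL\to B$. It is therefore identified with a $c$-dimensional subspace
\[
K_b\subseteq H^0(L,N_L(-b))\cap\ker\beta.
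\]
For two distinct general points $b,b'$ we have $H^0(N_L(-b-b'))=0$, so the sum $K_b+K_{b'}$ is direct. On the other hand, the image of $ds$ has codimension $c+1$ in a symplectic vector space of dimension $2n$. Hence $\beta$ has rank at least $2n-2-2c$. Since $\dim Z=2n-2$, it follows that
\[
\ker\beta=K_b\oplus K_{b'}
\qquad\text{and}\qquad
\ker\beta\cap H^0(N_L(-b))=K_b .
\]

Let $\cF\subseteq Z$ be a general local leaf of $\ker\beta$. It has dimension $2c$. By the second equality, the lines of $\cF$ sweep out a germ of dimension $c+1$ in $B$, a $c$-dimensional family of them passes through a general point $b$ of that germ, and $s$ is constant along the fibers of $p^{-1}(\cF)\to B$. The lines through $b$ fill an open subset of the germ and lie in its projective tangent space at $b$. So the germ is open in a linear space $\PP^{c+1}$, and $\cF$ is open in the Grassmannian of lines in this space.

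Choose a plane $\Pi\subseteq\PP^{c+1}$ containing a line of $\cF$. Consider the component, meeting $\cF$, of the family of points of $Z$ whose line lies in $\Pi$. The curves $s(L)$ in this family sweep out an irreducible algebraic surface in $G$, generically finite over $\Pi$. The preimage of a general line of $\Pi$ in this surface is irreducible by Bertini's theorem, and it contains a section. So the surface is a rational section of $G$ over $\Pi$.

Consequently $[s]$ is invariant under the monodromy of the family of lines in $\Pi$. By the choice of $s$, this monodromy is trivial on $W$, and hence on $H$. This contradicts Lemma~\ref{lem:plane}.
\end{proof}

\section{Moving zero-cycles along lines}\label{sect:cycles}

We test for coniveau with zero-cycles, following Bloch and Srinivas \cite{BlS}. Let $K$ be an algebraic closure of $\C(X)$. Put $H^k(K)=\varinjlim H^k(S)$, where $S$ runs over the spectra of the smooth finitely generated $\C$-subalgebras of $K$. For a complex variety $Y$, a class $w\in H^k(Y)$ and a point $y\in Y(K)$, set
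\[
w(y)=y^*w\in H^k(K).
\]
We extend this linearly to zero-cycles. If $Y$ is smooth and projective, one can compute $w(z)$ by spreading $z$ out to a cycle on $S\times Y$ and applying its cohomology class to $w$. Hence $w(z)$ depends only on the class of $z$ in $\CH_0(Y_K)$. For the same reason, if $Y$ is a smooth projective family over some base, then $w$ defines a map on $\CH_0$ of the fiber over any $K$-point.

\begin{lem}\label{lem:criterion}
A class $w\in H^k(X)$ lies in $N^1H^k(X)$ if and only if it vanishes on $\CH_0(X_K)$.
\end{lem}

\begin{proof}
Zero-cycles can be moved off any divisor, which gives one direction. Conversely, suppose that $w$ vanishes on the generic point of $X$. Then it vanishes on a finite \'etale cover of a dense open subset, and we take the trace.
\end{proof}

Let $A$ be an abelian variety of dimension $n$ over $K$. The Pontryagin product $*$ makes $\CH_0(A)$ a ring. Let $I$ be the ideal of cycles of degree zero. By Bloch \cite{Bloch} and Beauville \cite{Beau}, there is a decomposition
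\begin{equation}\label{eq:Beauville}
\CH_0(A)=\bigoplus_{i=0}^n\CH_0(A)_{(i)},
\qquad
I^{*d}=\bigoplus_{i\geq d}\CH_0(A)_{(i)},
\end{equation}
where multiplication by $N$ acts on $\CH_0(A)_{(i)}$ by $N^i$ under pushforward. In particular $I$ is nilpotent. We write $\{a\}$ for the cycle of a point $a$. The logarithms $\log\{a\}$ span $I$ modulo $I^{*2}$, and $\{Na\}=\exp(N\log\{a\})$.

\begin{lem}\label{lem:abelian}
Let $Y$ be smooth and quasi-projective over $K$, of pure dimension $d-1$, and let $g\colon Y\to A$ be a morphism. Suppose that the closure of the cycle $g_*[Y]$ is numerically equivalent to a nonzero multiple of $\theta^{n-d+1}$, with $\theta$ ample. Then the cycles $\{g(y)\}$, for $y\in Y(K)$, span $\CH_0(A)/I^{*d}$.
\end{lem}

\begin{proof}
Zero-cycles on a smooth compactification can be moved into $Y$, so we may assume that $Y$ is projective. By the projection formula, the image of $\CH_0(Y)$ contains $g_*[Y]\cdot\CH^{d-1}(A)$.

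In the Chow--K\"unneth decomposition of the motive $h(A)$ \cite{DM}, the group $\CH_0(A)_{(i)}$ is the group of zero-cycles of $h^{2n-i}(A)$. Multiplication by $g_*[Y]$, followed by projection, is a morphism from a Tate twist of $h(A)$ to $\bigoplus_{i<d}h^{2n-i}(A)$. It is surjective on cohomology by the hard Lefschetz theorem. Since the standard conjectures hold for abelian varieties \cite{Lieb}, it has a right inverse modulo homological equivalence. Homologically trivial endomorphisms of these motives are nilpotent \cite{Kimura}, so it has a right inverse as a morphism of Chow motives. It is therefore surjective on zero-cycles.
\end{proof}

We return to the fibration. Fix a smooth complete intersection $\Sigma\subseteq X$ of dimension $n$ that is finite over $B$. Because $f$ is equidimensional, general hypersurfaces of high degree will do. For $b\in B^\circ(K)$, let $z_b\in\CH_0(X_b)$ be the class of the fiber of $\Sigma$, and let $I_b\subseteq\CH_0(G_b)$ be the ideal of cycles of degree zero. The action of $G_b$ makes $\CH_0(X_b)$ a cyclic module over $\CH_0(G_b)$. Since $z_b$ has nonzero degree and $I_b$ is nilpotent, $z_b$ is a generator.

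Fix a section $s$ as in Proposition~\ref{prop:moving}, and a general flag of linear subspaces
\[
B_0\subseteq B_1\subseteq\dots\subseteq B_n=B,\qquad X_d=f^{-1}(B_d).
\]
Each $X_d$ is smooth. Choose a point of $Z$ over the line $B_1$. For $d\geq1$, let $Z_d$ be the component through this point of the set of points of $Z$ whose line lies in $B_d$. The restriction of $s$ to $p^{-1}(Z_d)$ is generically finite onto its image.

\begin{prop}\label{prop:span}
Let $1\leq d\leq n$, and let $Z'\subseteq Z_d$ be a dense Zariski open set. There is a dense open set $U\subseteq B_d^\circ$ with the following property. For every $b\in U(K)$, the space $\CH_0(G_b)/I_b^{*d}$ is spanned by the cycles $\{s(y)\}$, where $y$ runs over the $K$-points of $p^{-1}(Z')$ that lie over $b$.
\end{prop}

\begin{proof}
Let $Y_b$ be the fiber of the smooth morphism $p^{-1}(Z')\to B_d$ over $b$. Over a suitable dense open set $U$, the closures of the cycles $s_*[Y_b]$ form a family of nonzero effective cycles of dimension $d-1$ in the abelian varieties $G_b$. Their cohomology class is invariant under $\pi_1(U)$, which surjects onto $\pi_1(B^\circ)$. By (F3) it is a multiple of a power of the polarization, so Lemma~\ref{lem:abelian} applies.
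\end{proof}

\begin{cor}\label{cor:step}
Let $w\in H^*(X)$ and $1\leq d\leq n$. Suppose that $w$ vanishes on all zero-cycles of $(X_{d-1})_K$. Suppose also that it vanishes on $I_b^{*d}*z_b$ for all $K$-points $b$ of some dense open subset of $B_d^\circ$. Then $w$ vanishes on all zero-cycles of $(X_d)_K$.
\end{cor}

\begin{proof}
As $X_d$ is smooth, it is enough to consider zero-cycles on the fibers over a dense open subset of $B_d$. By Proposition~\ref{prop:span} and the second hypothesis, we may take a cycle of the form $\{s(y)\}*z_b$. Let $L\subseteq B_d$ be the line through $b$ that belongs to $y$. Our cycle is a fiber of the finite map to $L$ from the translate of the curve $\Sigma\cap X_L$ by $s$. It is rationally equivalent to the fiber over a point of $L\cap B_{d-1}$, and $w$ vanishes on that fiber.
\end{proof}

\section{The degree along the base}\label{sect:bigrading}

Let $m$ be a nonzero isotropic divisor class that is not proportional to $\ell$. It is unique up to a scalar, and $q(\ell,m)\neq0$. Through the Looijenga--Lunts--Verbitsky Lie algebra \cite{LL,Ver}, the pair $(\ell,m)$ determines a decomposition
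\[
H^k(X)=\bigoplus_jH^k_j
\]
that depends only on the ring structure. We call $j$ the \emph{degree along the base}. The following properties are established in \cite{SY}.

\begin{enumerate}
\item[(B1)] Cup product with $\ell$ maps $H^k_j$ to $H^{k+2}_{j+2}$. For $j\leq n$, the map $\ell^{n-j}\colon H^k_j\to H^{k+2n-2j}_{2n-j}$ is an isomorphism.
\item[(B2)] Exchanging $\ell$ and $m$ replaces $H^k_j$ by $H^k_{k-j}$.
\item[(B3)] The subspaces $\bigoplus_{a\geq j}H^k_a$ form the perverse filtration of $f$, up to indexing.
\end{enumerate}

Call a class in $H^k_j$ \emph{primitive} if $j\leq n$ and it is killed by $\ell^{n-j+1}$. By (B1), every class in $H^k_j$ is the sum of a multiple of $\ell$ and a primitive class, with no primitive term when $j>n$. The subspace $\SH^\perp$ is a module over the Lie algebra, so it is compatible with both of these decompositions. Note that multiples of $\ell$ lie in $N^1$.

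\begin{lem}\label{lem:restriction}
If $w\in H^*(X)$ satisfies $\ell^{n-d}w=0$, then $w|_{X_d}=0$.
\end{lem}

\begin{proof}
By the decomposition theorem, $Rf_*\Q$ is a sum of shifts of perverse sheaves $P$ that satisfy the hard Lefschetz theorem on $B$; see \cite{dCM}. Both $\ell$ and restriction to $B_d$ respect the decomposition. So we may assume that $0\neq w\in H^r(B,P)$. Put $c=n-d$. Since $\ell^cw=0$, we have $r>-c$. The operator $\ell^c$ factors as
\[
H^r(B,P)\longrightarrow H^r(B_d,P|_{B_d})\longrightarrow H^{r+2c}(B,P).
\]
The complex $P|_{B_d}[-c]$ is perverse, and by the weak Lefschetz theorem the second map is injective for $r>-c$.
\end{proof}

\begin{lem}\label{lem:vanishing}
Let $w\in H^k_j$ be primitive, with $j\geq1$. Then $w|_{X_{j-1}}=0$, and $w$ vanishes on $I_b^{*d}*z_b$ for all $d>k-j$ and all $b\in B^\circ(K)$.
\end{lem}

\begin{proof}
The first assertion is Lemma~\ref{lem:restriction}. Pull $w$ back by the action $G^\circ\times_B\Sigma\to X$, and push it forward to a class $\omega\in H^k(G^\circ)$. Then $\omega(r)=w(r*z_b)$ for every $r\in\CH_0(G_b)$. Decompose
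\[
\omega=\sum_i\omega_i,\qquad\omega_i\in H^{k-i}\bigl(B^\circ,{\textstyle\bigwedge^i}V^\vee\bigr),
\]
so that multiplication by $N$ acts on $\omega_i$ by $N^i$ under pullback. Each $\omega_i$ restricts to zero over $B_{j-1}$. By the Lefschetz theorem for quasi-projective varieties, restriction to $B^\circ_{j-1}$ is injective on the cohomology of a local system in degrees at most $j-1$. So $\omega_i=0$ for $i>k-j$. By comparing eigenvalues, $\omega_i$ vanishes on $\CH_0(G_b)_{(i')}$ for $i'\neq i$. The lemma now follows from \eqref{eq:Beauville}.
\end{proof}

\begin{prop}\label{prop:unbalanced}
\leavevmode
\begin{enumerate}
\item If $2j>k$, then $H^k_j\subseteq N^1H^k(X)$.
\item Let $w\in H^{2j}_j$ be primitive, with $j\geq1$. If $w$ vanishes on $I_b^{*j}*z_b$ for all $K$-points $b$ of a dense open subset of $B_j^\circ$, then $w\in N^1H^{2j}(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
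In (1) it is enough to treat a primitive class $w$. In both cases $w$ vanishes on $X_{j-1}$. We apply Corollary~\ref{cor:step} successively for $d=j,\dots,n$. Its second hypothesis follows from Lemma~\ref{lem:vanishing}, except for $d=j$ in (2), where it is assumed. So $w$ vanishes on $\CH_0(X_K)$, and Lemma~\ref{lem:criterion} finishes the proof.
\end{proof}

\section{Translations and the inductive step}\label{sect:translations}

It remains to understand the spaces $H^{2j}_j$. They contain $\sigma^j$ after complexification, so we now have to use the condition of being orthogonal to $\SH$. We do this through the classes in $T$, which are not classes of algebraic sections but are classes of $C^\infty$ ones.

Let $t\in T$ be an element whose image in $H^1(B,\Gamma_\Q)$ comes from $H^1(B,\Gamma)$. Such elements span $T$. The sheaf of $C^\infty$ sections of $T^*B$ is fine, so $t$ is the class of a global $C^\infty$ section $\tilde t$ of $T^*B/\Gamma$. Translation by $\tilde t$ is a diffeomorphism $\tau_t$ of $X$ that commutes with $f$.

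\begin{lem}\label{lem:translation}
The operator $\tau_t^*$ on $H^*(X)$ is unipotent. Put $\iota_t=\log\tau_t^*$. For every $w\in\SH^\perp\cap H^{2j}_j$ with $1\leq j\leq n$, there is a class $w'\in\SH^\perp\cap H^{2j-2}(X)$ such that $\iota_tw$ and $\ell w'$ have the same restriction to $X_j$.
\end{lem}

\begin{proof}
Locally on $B$, the section $\tilde t$ lifts to $T^*B$, and so $\tau_t$ is isotopic to the identity over the base. It therefore acts trivially on the perverse cohomology sheaves of $Rf_*\Q$. By (B3), the operator $\tau_t^*$ is unipotent and $\iota_tw\in\bigoplus_{a>j}H^{2j}_a$. A ring automorphism of $H^*(X)$ preserves $\SH$ and $\SH^\perp$, so $\iota_tw\in\SH^\perp$.

Write $\iota_tw=\ell w'+u$, where $w'\in\SH^\perp$ and $u$ is a sum of primitive classes whose degree along the base is greater than $j$. Then $\ell^{n-j}u=0$, and Lemma~\ref{lem:restriction} gives $u|_{X_j}=0$.
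\end{proof}

\begin{prop}\label{prop:induction}
Let $j\geq2$, and suppose that $\SH^\perp\cap H^{2j-2}(X)\subseteq N^1$. Then $\SH^\perp\cap H^{2j}_j\subseteq N^1$.
\end{prop}

\begin{proof}
It is enough to treat a primitive class $w\in\SH^\perp\cap H^{2j}_j$, so we may assume $j\leq n$. In this proof we write $Z$ for $Z_j$, and $p\colon\cL\to Z$ for the family of lines in $B_j$. Let $\pi\colon G_\cL\to\cL$ be the pullback of $G$. Let $\cC=\cL\times_B\Sigma$, which is smooth and finite over $\cL$. Pull $w$ back by the map
\[
G_\cL\times_\cL\cC\longrightarrow X_j,\qquad(g,y,x)\longmapsto(g+s(y))\cdot x,
\]
and push it forward to a class $\omega\in H^{2j}(G_\cL)$.

\medskip
\emph{Step 1: the linear part of $\omega$.}
The complex of relative chains $R\pi_!\pi^!\Q$ has the cohomology sheaf $\bigwedge^i\Gamma_\Q$ in degree $-i$, and multiplication by $N$ acts on this sheaf by $N^i$. The complex is therefore the sum of its shifted cohomology sheaves, and
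\[
H^{2j}(G_\cL)=\bigoplus_i\Ext^{2j-i}_\cL\bigl({\textstyle\bigwedge^i}\Gamma_\Q,\Q\bigr).
\]
Let $\omega_1\in\Ext^{2j-1}_\cL(\Gamma_\Q,\Q)$ be the component of $\omega$ with $i=1$. For a continuous section $a$ of $G_\cL$, the class $(Na)^*\omega$ is a polynomial in $N$, and its linear coefficient is $\omega_1([a])$. The same is true after any base change.

We have $Rp_*\Gamma_\Q=H[-1]$, where $H=T\oplus W$ is constant on $Z$. Verdier duality for $p$ gives an isomorphism
\[
\Ext^{2j-1}_\cL(\Gamma_\Q,\Q)\cong\Hom\bigl(H,H^{2j-2}(Z)\bigr),
\]
which takes $\omega_1$ to the map $e\mapsto p_*\omega_1(e)$. Choose bases of $T$ and of $W$. Let $e$ run over their union, and let $e^*$ be the dual basis for the pairing on $H$. Then
\begin{equation}\label{eq:linear}
\omega_1=\sum_ep^*\alpha_e\cup\langle e,-\rangle,
\qquad
\alpha_e=p_*\omega_1(e^*)\in H^{2j-2}(Z).
\end{equation}
Since $T$ and $W$ are orthogonal, $e^*$ lies in $T$ whenever $e$ does.

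\medskip
\emph{Step 2: the terms coming from $T$.}
Let $t\in T$ be as above. Let $\gamma\colon\cC\to X_j$ be the morphism $(y,x)\mapsto s(y)\cdot x$. By the definition of $\omega$, the class $(N\tilde t)^*\omega$ is the pushforward to $\cL$ of
\[
\gamma^*(\tau_t^N)^*w=\gamma^*\exp(N\iota_t)w.
\]
Take linear coefficients and apply Lemma~\ref{lem:translation}. We find that $p_*\omega_1(t)$ is the pushforward of $\gamma^*(\ell w')$ along the family of curves $\cC\to Z$.

At the generic point of $Z$, this pushforward is the value of $w'$ on a zero-cycle of $X$, namely on the image of the divisor cut out on the curve by $\ell$. By hypothesis $w'\in N^1$, so this value is zero. After shrinking $Z$, we may therefore assume that $\alpha_e=0$ for all basis vectors $e\in T$.

\medskip
\emph{Step 3: the terms coming from $W$.}
Let $y\in\cL^\circ(K)$ lie over $b\in B_j^\circ(K)$, and let $a\in G_b(K)$. Spread these out to a morphism $S\to\cL^\circ$ and an algebraic section $a$ of the abelian scheme $G_S$. In $H^{2j}(K)$ we have
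\[
(Na)^*\omega=w\bigl(\{Na\}*\{s(y)\}*z_b\bigr).
\]
Take linear coefficients again. By \eqref{eq:linear} and Step~2, we obtain
\[
w\bigl(\log\{a\}*\{s(y)\}*z_b\bigr)=\sum_{e\in W}y^*p^*\alpha_e\cup\langle y^*e,[a]\rangle .
\]
A multiple of $e\in W$ is the class of an algebraic section $a'$. The class $\langle[a'],[a]\rangle\in H^2(S)$ is proportional to the first Chern class of the pullback of the Poincar\'e bundle by $(a',a)$, so it vanishes on a dense open subset of $S$. Hence
\begin{equation}\label{eq:final}
w\bigl(\log\{a\}*\{s(y)\}*z_b\bigr)=0 .
\end{equation}

\medskip
\emph{Step 4: conclusion.}
Apply Proposition~\ref{prop:span}, with $d=j$, to the open set obtained in Step~2. For $b\in U(K)$, the cycles $\{s(y)\}$ span $\CH_0(G_b)$ modulo $I_b^{*j}$. The cycles $\log\{a\}$ generate the ideal $I_b$. So the products $\log\{a\}*\{s(y)\}$ span $I_b$ modulo $I_b^{*(j+1)}$. By Lemma~\ref{lem:vanishing}, the class $w$ vanishes on $I_b^{*(j+1)}*z_b$. Together with \eqref{eq:final}, this shows that it vanishes on $I_b^{*j}*z_b$. Proposition~\ref{prop:unbalanced}(2) now gives $w\in N^1$.
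\end{proof}

\section{Proof of the main theorem}\label{sect:proof}

We drop the standing assumptions of the previous four sections. The following lemma lets us treat any isotropic divisor class as the class of a fibration.

\begin{lem}\label{lem:model}
Let $m$ be a nonzero isotropic divisor class on $X$. Then there are a projective irreducible holomorphic symplectic manifold $X'$, a Lagrangian fibration $X'\to\PP^n$, and an isomorphism of rings and Hodge structures $\phi\colon H^*(X)\to H^*(X')$, such that $\phi(N^1)=N^1$ and $\phi(m)$ is proportional to the pullback of the hyperplane class.
\end{lem}

\begin{proof}
After a change of sign, a product of reflections in prime exceptional divisors takes $m$ into the closure of the birational K\"ahler cone. These reflections are monodromy operators that preserve the Hodge structure \cite[\S6]{MarSur}. On a very general deformation preserving the new class, that class is nef, and so it defines a fibration by Theorem~\ref{thm:SYZ}. By \cite{Mat17} and Theorem~\ref{thm:base}, it then defines a Lagrangian fibration over $\PP^n$ on a birational model $X'$ of $X$.

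The resulting map $H^2(X)\to H^2(X')$ is a parallel transport operator that preserves the Hodge structure. By the Torelli theorem and a theorem of Huybrechts \cite[Thm.~3.2]{MarSur}, it is induced by an algebraic cycle of dimension $2n$ on $X\times X'$ that is a limit of graphs of isomorphisms. This cycle induces a ring isomorphism $\phi$, and its transpose induces $\phi^{-1}$. Both cycles act on zero-cycles, so both maps preserve $N^1$ by Lemma~\ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $X$ has Picard number two. By Lemma~\ref{lem:model}, we may assume that $\ell$ is the class of a Lagrangian fibration over $\PP^n$. Let $m$ be the other isotropic class. Proposition~\ref{prop:unbalanced}(1) gives $H^k_j\subseteq N^1$ for $2j>k$. Now apply the same proposition to the model that Lemma~\ref{lem:model} provides for $m$. By (B2), this gives $H^k_j\subseteq N^1$ for $2j<k$. Since $\SH^\perp$ is zero in degrees at most two, Proposition~\ref{prop:induction} and induction on the degree show that $\SH^\perp\subseteq N^1$.

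In general, put $X$ into a smooth projective family over a smooth irreducible base, in which $\ell$ and a polarization $h$ stay algebraic and the very general fiber has Picard number two. For each integer $r$, consider the set of points $u$ of the base for which $\SH^\perp\subseteq H^*(X_u)$ vanishes on the complement of some divisor in $|rh|$. This set is constructible, by the generic topological triviality of algebraic families. By the first part, the union of these sets contains every very general point. So one of them contains a dense Zariski open set.

We can therefore choose fibers $X_{u_i}$ converging to $X$, with such divisors $E_i$ converging to a divisor $E\subseteq X$. Any compact topological cycle in $X\setminus E$ can be transported into $X_{u_i}\setminus E_i$ for large $i$. Hence $\SH^\perp$ vanishes on $X\setminus E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
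By Deligne \cite[Cor.~8.2.8]{Del}, the space $N^1H^k(X)$ is the image of $H^{k-2}(\tilde E)$, where $\tilde E$ is a resolution of a suitable divisor in $X$.

The odd cohomology lies in $\SH^\perp$, and hence in $N^1$. In particular $H^1(\tilde E)$ surjects onto $H^3(X)$, so $\Pic^0(\tilde E)$ surjects onto $J^3(X)$. This proves (1).

A Hodge class in $N^1H^4(X)$ lifts to a Hodge class in $H^2(\tilde E)$, and is therefore algebraic. So all Hodge classes in $\SH^\perp\cap H^4(X)$ are algebraic. The integral of $c_2(X)\alpha^{2n-2}$ is a positive constant times $q(\alpha)^{n-1}$ for all $\alpha\in H^2(X)$. The component of $c_2(X)$ in $\SH$ is thus a nonzero multiple of $q^\vee$. Its other component is algebraic, and so $q^\vee$ is algebraic. Finally, $\SH\cap H^4(X)=\Sym^2H^2(X)$, and every Hodge class in this space is the sum of products of divisor classes and a Hodge class in $\Sym^2T$. This proves (2).

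Let $q_T^\vee\in\Sym^2T$ be dual to the restriction of $q$ to $T$. It differs from $q^\vee$ by products of divisor classes, so it is algebraic. By Theorem~\ref{main}, the algebra $H^*(X)/N^1$ is a quotient of $\Sym^*T/(q_T^\vee)$. Under the hypothesis of (3), we have $\dim T\geq3$, and the Hodge group of $T$ is $\mathrm{SO}(T)$ \cite{Zar}. The graded pieces of $\Sym^*T/(q_T^\vee)$ are then irreducible Hodge structures, and the piece of weight $2k$ has the nonzero $(2k,0)$-part $\C\sigma^k$. So a Hodge substructure of $H^r(X)$ with zero $(r,0)$-part maps to zero in $H^r(X)/N^1$. Moreover, the Hodge classes in $\Sym^2T$ are the multiples of $q_T^\vee$. This proves (3).
\end{proof}

\begin{remark}\label{rmk:ranktwo}
The conclusion of Corollary~\ref{cor:main}(3) also holds when $\dim T=2$, that is, when $X$ has maximal Picard number. In that case the piece of $\Sym^*T/(q_T^\vee)$ of weight $2k>0$ is spanned over $\C$ by $\sigma^k$ and $\bar\sigma^k$, and the same proof applies. This covers the case $b_2(X)=4$.
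\end{remark}

\begin{remark}
The deformation to Picard number two cannot be omitted from the proof. Let $X=S^{[n]}$ for an elliptic K3 surface $S\to\PP^1$. A general line $L\subseteq\PP^n$ is a pencil of divisors of degree $n$ on $\PP^1$, and $V|_{L^\circ}$ is the direct image of the variation of $S$ under the corresponding map $\PP^1\to L$. So $H_L$ does not depend on $L$, and Lemma~\ref{lem:plane} fails. Here the monodromy around the diagonal does have the eigenvalue $-1$.

Coniveau can only increase under specialization, which is how such fibrations are recovered at the end of the proof. For the same reason, Theorem~\ref{main} gives no information about a general polarized deformation of $X$.
\end{remark}

\end{document}
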